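\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\Delta_Q}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\SSS}{\mathfrak{S}}
\newcommand{\mc}{\mathcal}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\begin{document}

\title[The largest exception for a definite quadratic form]{The largest exception to the local-global principle for a positive definite quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a positive definite integral quadratic form in $n$ variables, of discriminant $\D$. For every $n\ge5$ we show that any positive integer $k$ which $Q$ represents locally, but not globally, is $O(\D)$. This is best possible. For $n=5$ the proof depends on an asymptotic formula that holds for $k\ge\D^{1-\delta}$, beyond the range of Kloosterman's method. For $n=4$ we obtain the bound $O(\D^{3/2+\ve})$ under the strong local solubility condition.
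\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge4$ and let $Q(x)=x^T\mathbf Ax$ be a positive definite quadratic form in $n$ variables, where $\mathbf A$ is a symmetric integer matrix of determinant $\D$. We ask how large a positive integer $k$ must be, in terms of $\D$, before local solubility of $Q(x)=k$ guarantees a solution in $\Z^n$. Our terminology is that of Browning and Dietmann \cite{BD}.

\subsection{Forms in five or more variables}

The pair $(k,Q)$ satisfies the weak local solubility condition, or weak \textsf{LSC}, if $Q(x)\equiv k$ is soluble modulo every prime power. Let $\kk_n(Q)$ be the largest $k$ with this property that is not represented by $Q$, or $0$ if there is none. Tartakowsky proved that $\kk_n(Q)$ is finite for $n\ge5$. Watson's form
\begin{equation}\label{ex}
2(X_1^2+\cdots+X_{n-1}^2)+(k+2)X_n^2\qquad(k\text{ odd})
\end{equation}
represents $k$ locally but not globally, so that $\kk_n(Q)$ can be of order $\D$. Watson \cite{W} obtained a matching upper bound for $n\ge10$, and the bound $O(\D^{5/(n-4)+1/n})$ for $5\le n\le9$. His exponents were reduced by Hsia and Icaza \cite{HI} for $n=5,6$, and by Browning and Dietmann \cite[Theorem 3]{BD} for $n=7,8,9$, to the following values.
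\begin{center}
\begin{tabular}{|l||c|c|c|c|c|}\hline
$n$&5&6&7&8&9\\\hline
exponent&$3.400..$&$2.333..$&$1.752..$&$1.341..$&$1.088..$\\\hline
\end{tabular}
\end{center}
Our main result gives the correct order of magnitude throughout Tartakowsky's range.

\begin{theorem}\label{t1}
Let $n\ge5$ and let $Q\in\Z[X_1,\ldots,X_n]$ be a positive definite quadratic form. Then $\kk_n(Q)\ll\D$.
\end{theorem}

The difficult case is $n=5$. The expected number of representations then has order $k^{3/2}\D^{-1/2}$, while square-root cancellation in every complete exponential sum produces an error $O(k^{1+\ve})$. Thus Kloosterman's method needs $k>\D^{1+\ve}$. We pass this barrier by a power of $\D$. Let $\SSS(k,Q)$ be the singular series, and let $\Sigma_5\ll\D$ be the last successive minimum of $Q$.

\begin{theorem}\label{t2}
For each $\eta>0$ there exists $\delta>0$ with the following property. Let $n=5$, $\Sigma_5\le\D^{1-\eta}$ and $k\ge\D^{1-\delta}$. Assume that $\mathbf A$ has rank at least $4$ modulo every prime divisor of $k$. Then
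$$
\#\{x\in\Z^5:Q(x)=k\}=\frac{4\pi^2k^{3/2}}{3\D^{1/2}}\big(\SSS(k,Q)+O_\eta(k^{-\delta})\big).
$$
\end{theorem}

In particular, for these forms every exception coprime to $2\D$ is $O_\eta(\D^{1-\delta})$. The condition on $\Sigma_5$ is needed because of \eqref{ex}. Some condition on $k$ is needed too. Indeed, the form
$$
X_1^2+X_2^2+7(X_3^2+X_4^2)+4(7^iX_1+7^{2i}X_5)^2
$$
has $\D=196\cdot7^{4i}$ and $\Sigma_5\ll\D^{1/2}$, and it represents $3\cdot7^{4i}$ locally. In an integral representation $x_1,\ldots,x_4$ would be divisible by $7^i$, and then by $7^{2i}$. This leads to $y_1^2+y_2^2+7(y_3^2+y_4^2)+4y_5^2=3$, which is insoluble.

\subsection{Quaternary forms}

When $n=4$ there may be infinitely many exceptions under weak \textsf{LSC}. The pair $(k,Q)$ satisfies strong \textsf{LSC} if, for each prime $p$, there is an $x$ with $p\nmid\mathbf Ax$ and $Q(x)\equiv k$ modulo $p$ (modulo $8$ if $p=2$). Let $\kk_4^*(Q)$ be the largest exception under this condition.

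Browning and Dietmann showed that $\kk_4^*(Q)\ll\D^{10+\ve}$. Later work has used modular forms. Rouse \cite{R2} reduced the exponent to $4+\ve$, having earlier obtained $2+\ve$ for fundamental discriminants \cite{R1}. The estimates of Waibel \cite{Wa} give $2+\ve$ when $k$ is coprime to $\D$. For prime discriminants, Rouse and Thompson \cite{RT} obtain an exponent between $7/4+\ve$ and $2+\ve$, depending on the minimum of the dual form. We improve all of these exponents.

\begin{theorem}\label{t3}
Let $Q\in\Z[X_1,\ldots,X_4]$ be a positive definite quadratic form. Then $\kk_4^*(Q)\ll_\ve\D^{3/2+\ve}$ for any $\ve>0$.
\end{theorem}

The constant here is ineffective, since we use Siegel's bound for $L(1,\chi)$. By \eqref{ex} the exponent cannot be less than $1$. We have not been able to decide whether $1+\ve$ is admissible.

\subsection{Outline of the paper}

In \S\ref{s2} we state four propositions and deduce Theorems \ref{t1} and \ref{t2}. In \S\ref{s3} we apply a variant of the $\delta$-method of Duke, Friedlander and Iwaniec \cite{DFI} and Heath-Brown \cite{HB}. The local arguments are in \S\ref{s4}. They use a reduction modelled on \cite[Lemma 2]{BD} and, as in Watson's work, equations with linear terms. This much suffices for $n\ge6$.

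The quinary case occupies \S\ref{s5}. We need cancellation in a sum of Sali\'e sums modulo $q$, evaluated at a quadratic form, in five variables that typically have length $q^{1/5}$. We obtain it from the shifts of Burgess \cite{Bu} and Friedlander and Iwaniec \cite{FI}. The resulting complete sums are controlled by Xu's idea \cite{Xu} of deducing a stratification from high moments, which has also been used in \cite{PX,FKMS}. Theorem \ref{t3} is proved in \S\ref{s6}.

\begin{notation}
Implied constants may depend on $n$, $\ve$ and $\eta$, and the value of $\ve>0$ may change from line to line. We put $e(\alpha)=e^{2\pi i\alpha}$ and $e_q(\alpha)=e(\alpha/q)$. The $p$-adic valuation is $\nu_p$, and $\sum^*$ denotes a sum over reduced residues.
\end{notation}

\section{Preliminaries}\label{s2}

From now on we only require $Q$ to have integer coefficients, so that $2\mathbf A$ is integral. We give $L=\Z^n$ the inner product $\langle x,y\rangle=2x^T\mathbf Ay$. Thus $|x|^2=2Q(x)$, and $L$ has determinant $D=2^n\D$. Let $L^*$ be the dual lattice. Let $N_1,\ldots,N_n$ be the invariant factors of $L^*/L$, with $N_{i+1}\mid N_i$, and put $N=N_1$.

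We use the following standard facts from the geometry of numbers. A lattice with successive minima $\mu_i$ has $O(\prod_i(1+\rho/\mu_i))$ points in any ball of radius $\rho$. If $1\le\lambda_1\le\cdots\le\lambda_n$ are the minima of $L$, then $\prod\lambda_i\asymp D^{1/2}$ and the minima of $L^*$ have order $1/\lambda_n,\ldots,1/\lambda_1$.

Fix a shortest non-zero vector $v_0\in L^*$. Then $L_0=L\cap v_0^\perp$ has determinant
$$
D_0=D|v_0|^2\asymp D/\lambda_n^2 .
$$

We shall consider polynomials
\begin{equation}\label{F}
F(x)=Q(x+\xi)-k,\qquad \xi\in L^*,\quad k>0,\quad k-Q(\xi)\in\Z .
\end{equation}
They have integer coefficients, and $2Dk\in\Z$. Let $r(F)$ be the number of zeros of $F$ in $L$. Let $\sigma_p(F)$ be the usual $p$-adic density of zeros, and put
$$
\SSS(F)=\prod_p\sigma_p(F),\qquad M(F)=\frac{(2\pi)^{n/2}}{\Gamma(n/2)}\,\frac{\SSS(F)k^{n/2-1}}{D^{1/2}}.
$$

\begin{pro}\label{p1}
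For $n\ge4$ and $k\ge1$ we have
$$
r(F)=M(F)+O(D^nk^{(n-1)/4+\ve}).
$$
If $n\ge5$ and $\xi=0$, the error is $O\big((kD)^\ve k^{(n-1)/4}(D/D_0)^{(n-5)/4}\big)$.
\end{pro}

\begin{pro}\label{p2}
For each $\eta>0$ there exists $\delta>0$ such that the following holds. If $n=5$, $D_0\ge D^\eta$, $k\ge D^{1-\delta}$ and
\begin{equation}\label{gcd}
\gcd(k,N)\le2N/N_2,
\end{equation}
then $r(Q-k)=M(Q-k)+O(k^{3/2-\delta}D^{-1/2})$.
\end{pro}

Note that \eqref{gcd} holds if $\nu_p(N_2)\le\nu_p(2)$ for every $p\mid k$.

Call $(k,Q)$ \emph{admissible} if for every prime $p$ there exists $x\in\Z_p^n$ with $Q(x)=k$ and $\nabla Q(x)\notin2p\Z_p^n$. By Hensel's lemma, strong \textsf{LSC} implies admissibility. When $p\nmid k$ every $p$-adic solution satisfies the gradient condition, since $x\cdot\nabla Q(x)=2k$.

\begin{pro}\label{p3}
Let $n\ge5$ and let $(k,Q)$ satisfy weak \textsf{LSC}. Then there is an admissible pair $(k',Q')$ in $n$ variables, with $k'/D'\ge k/D$, such that $Q$ represents $k$ if $Q'$ represents $k'$. When $n=5$ the new pair satisfies \eqref{gcd}.
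\end{pro}

If $D_0$ is small we shall cut $L$ into slices parallel to $L_0$. Choose $x_0\in L$ with $\langle x_0,v_0\rangle=1$, and let $\xi_0\in L_0^*$ be its projection to $v_0^\perp$. For $t\in\Z$ and $x\in L_0$ put
$$
F_t(x)=Q(x+tx_0)-k=Q(x+t\xi_0)-k_t,\qquad k_t=k-\frac{t^2D}{2D_0}.
$$
Let $H=(kD_0/D)^{1/2}$. For $|t|\le H$ we have $k_t\ge k/2$, and $F_t$ has the shape \eqref{F} in $n-1$ variables, with determinant $D_0$.

\begin{pro}\label{p4}
Let $n\ge4$ and let $(k,Q)$ be admissible. Then $\SSS(Q-k)\gg(kD)^{-\ve}$. There is a constant $C_n$ such that if $H\ge C_nD_0^{1/(n-3)}$, then
$$
\sum_{|t|\le H}\SSS(F_t)\gg H(kD)^{-\ve}.
$$
\end{pro}

Theorem \ref{t2} follows from Proposition \ref{p2}, after adjusting $\eta$ and $\delta$, because $D_0\asymp D/\Sigma_5$ and the rank condition implies \eqref{gcd}.

We next deduce Theorem \ref{t1}. By Proposition \ref{p3} it is enough to show that $Q$ represents $k$ when $(k,Q)$ is admissible, $k\ge CD$ with $C$ large, and \eqref{gcd} holds if $n=5$.

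Suppose first that $D_0\le k^{1/(8n)}$. Since $H\ge(CD_0)^{1/2}$, Proposition \ref{p4} supplies $t$ with $k_t\ge k/2$ and $\SSS(F_t)\gg k^{-\ve}$. Proposition \ref{p1}, in $n-1$ variables, gives
$$
r(F_t)/M(F_t)=1+O(D_0^nk^{-(n-4)/4+\ve})=1+O(k^{-1/8+\ve}).
$$
Hence $r(F_t)>0$ if $C$ is large.

Suppose instead that $D_0>k^{1/(8n)}$. We have $M(Q-k)\gg k^{n/2-1-\ve}D^{-1/2}$. For $n\ge6$ the relative error in Proposition \ref{p1} is
$$
\ll k^\ve(D/k)^{(n-3)/4}D_0^{-(n-5)/4}\ll k^{-1/(32n)+\ve}.
$$
For $n=5$ it is $O(k^{-\delta+\ve})$, by Proposition \ref{p2} with $\eta=1/40$. In both cases $r(Q-k)>0$, and Theorem \ref{t1} follows.

We finish this section with an estimate for lattice points that will be used repeatedly.

\begin{lemma}\label{l1}
Let $\Lambda$ be a lattice of rank $n$ with rational inner products. Let $b_1,\ldots,b_n$ be the invariant factors of $\Lambda/(\Lambda\cap\Lambda^*)$, with $b_{i+1}\mid b_i$. Then
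\begin{align}
\#\{v\in\Lambda:0<|v|\le\rho\}&\ll\rho(1+\rho)^{n-1}(b_1\cdots b_n)^{1/2},\label{ball}\\
\#\{v\in\Lambda:|v|=\rho\}&\ll(1+\rho)^nb_1^\ve(b_2^2b_3\cdots b_n)^{(n-1)/(2n)}.\label{sphere}
\end{align}
\end{lemma}

\begin{proof}
Put $b=b_1\cdots b_n$. If $\Lambda_1\subset\Lambda$ is a sublattice of any rank, then $\Lambda_1\cap\Lambda^*$ has index at most $b$ in $\Lambda_1$ and pairs integrally with it. Hence $\Lambda_1$ has covolume at least $b^{-1/2}$. The minima of $\Lambda$ therefore satisfy $\mu_1\cdots\mu_j\ge b^{-1/2}$ for every $j$, whence
\begin{equation}\label{minima}
\prod_i(1+1/\mu_i)\ll b^{1/2}.
\end{equation}
This gives \eqref{ball}, since its left side vanishes unless $\rho\ge\mu_1$.

Choose a basis $x_i$ of $\Lambda$ such that the $b_ix_i$ form a basis of $\Lambda\cap\Lambda^*$, and put $h=b_1/b_2$. Then $b_2\langle x_i,x_j\rangle\in\Z$ unless $i=j=1$. The integer $a=b_1|x_1|^2$ is coprime to $h$, for a common prime factor $p$ would give $b_1x_1/p\in\Lambda^*$. If $v=\sum t_ix_i$, then $b_1|v|^2\equiv at_1^2\pmod h$. Thus $|v|$ determines $t_1^2$ modulo $h$. It follows that $t_1$ lies in $O(h^\ve)$ classes modulo $h'$, where $h'$ is least with $h\mid h'^2$.

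Consequently $v$ lies in $O(h^\ve)$ cosets of the lattice $\Lambda'$ spanned by $h'x_1,x_2,\ldots,x_n$. The dual of $\Lambda'$ contains $b_2h'x_1$ and $b_2x_2,\ldots,b_nx_n$. Hence the minima $\mu_i'$ of $\Lambda'$ satisfy \eqref{minima} with $b_2^2b_3\cdots b_n$ in place of $b$. A line parallel to a shortest vector of $\Lambda'$ meets the sphere at most twice, so each coset contributes
$$
\ll\prod_{i\ge2}(1+\rho/\mu_i')\le(1+\rho)^n\prod_{i\ge1}(1+1/\mu_i')^{(n-1)/n}.
$$
This proves \eqref{sphere}.
\end{proof}

For $q\ge1$ we put
$$
\Lambda_q=L+qL^*,\qquad\kappa_q=\prod_i\gcd(q,N_i)\le D.
$$
Since $L\subset\Lambda_q\cap\Lambda_q^*$, Lemma \ref{l1} applies to $\Lambda_q$ with $b_i\mid N_i/\gcd(q,N_i)$. In particular $b_1\cdots b_n\le D/\kappa_q$.

\section{Setting up the circle method}\label{s3}

\subsection{A smooth dissection}

For $u>0$ define
$$
\psi(u)=2\sum_{j\ge1}(2\pi j^2u-1)e^{-\pi j^2u}.
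$$
The function $(2\pi t^2-1)e^{-\pi t^2}$ on $\R$ has Fourier transform $-2\pi t^2e^{-\pi t^2}$. From the definition and Poisson summation we obtain
\begin{equation}\label{psi}
\psi(u)\ll e^{-u},\qquad\psi(u)-1\ll e^{-1/u}.
\end{equation}
On $\R^2$, the function $(2\pi|z|^2-1)e^{-\pi|z|^2}$ is the negative of its Fourier transform. A planar lattice of covolume $1$ is congruent to its dual, so this function sums to zero over any such lattice. We apply this to $y^{-1/2}(\Z+\Z\tau)$, where $\tau=\alpha+iy$ and $y>0$. On collecting the multiples of each primitive vector we find that
\begin{equation}\label{unity}
\psi(1/y)+\sum_{q\ge1}\ \sum_{\substack{a\in\Z\\ \gcd(a,q)=1}}\psi\big(|q\tau-a|^2/y\big)=1 .
\end{equation}

We insert \eqref{unity} into $r(F)=\int_0^1\sum_{x\in L}e(F(x)\tau)\,d\alpha$ and average over $1/k\le y\le2/k$. The term $\psi(1/y)$ contributes $O(e^{-k/2}r(F))=O(1)$. In the other terms we write
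$$
\tau=a/q+w,\qquad w=z+iy,\qquad u=q^2|w|^2/y.
$$
Poisson summation in the classes modulo $q$ gives
\begin{equation}\label{poisson}
\sum_{x\in L}e(F(x)\tau)=\frac{e(-kw)}{D^{1/2}q^n(-iw)^{n/2}}\sum_{v\in L^*}G_q(a,v)\,e\Big(\frac{\langle\xi,v\rangle}q-\frac{Q(v)}{q^2w}\Big),
\end{equation}
where $G_q(a,v)=\sum_{x\in L/qL}e_q(aF(x)+\langle x,v\rangle)$. Put
$$
S_q(v)=\sideset{}{^*}\sum_{a\bmod q}G_q(a,v),\qquad
U_q(w)=\sum_{v\in L^*}\frac{S_q(v)}{q^{(n+1)/2}}\,e\Big(\frac{\langle\xi,v\rangle}q-\frac{Q(v)}{q^2w}\Big).
$$
The exponential in $U_q(w)$ has modulus $e^{-\pi|v|^2/u}$. We arrive at
\begin{equation}\label{circle}
r(F)=\frac k{D^{1/2}}\int_{1/k}^{2/k}\sum_{q\ge1}q^{(1-n)/2}\int_\R\frac{\psi(u)e(-kw)}{(-iw)^{n/2}}U_q(w)\,dz\,dy+O(1).
\end{equation}

Let $\rho$ run over the integral powers of $2$. In the range $\rho^2/4<u\le\rho^2$ we have $|w|\asymp\rho/(qk^{1/2})$ and $q\le\rho k^{1/2}$. This range therefore contributes
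\begin{equation}\label{dyadic}
\ll\frac{e^{-\rho^2/4}}{D^{1/2}}\Big(\frac{k^{1/2}}\rho\Big)^{n/2-1}\sum_{q\le\rho k^{1/2}}q^{-1/2}\sup_w|U_q(w)|
\end{equation}
to \eqref{circle}, the supremum being over the same range. The corresponding bound holds for any subset of the $q$ and $v$.

\subsection{Estimating $S_q(v)$}

Squaring the Gauss sum gives
$$
|G_q(a,v)|^2=q^n\sum_{h\in(L\cap qL^*)/qL}e_q\big(aQ(h)+\langle h,a\xi+v\rangle\big).
$$
There are $\kappa_q$ terms, so that
\begin{equation}\label{gauss}
|G_q(a,v)|\le q^{n/2}\kappa_q^{1/2}.
\end{equation}
Moreover $h\mapsto e_q(aQ(h))$ is a character of order at most $2$ on this group. Hence, when $\xi=0$, the sum $G_q(a,v)$ vanishes unless $2v\in q(L\cap qL^*)^*=\Lambda_q$.

For coprime $q,q'$ we have $S_{qq'}(v)=S_q(\bar q'v)S_{q'}(\bar qv)$. If $q$ is coprime to the integer $4D^2k$, then completing the square yields
\begin{equation}\label{kloos}
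S_q(v)=\epsilon_qq^{n/2}e_q(-\langle\xi,v\rangle)\sideset{}{^*}\sum_{a\bmod q}\Big(\frac aq\Big)^ne_q(-ak-\bar aQ(v)).
\end{equation}
Here $\epsilon_q$ has modulus $1$ and is independent of $v$, and rational numbers are read modulo $q$. The last sum is $O(q^{1/2+\ve})$, by the bounds of Weil and Sali\'e.

In general we factor $q=d_qf_qq_1$ into coprime parts. The part $d_q$ contains all the primes dividing $4D^2k$, the part $f_q$ is square-full, and $q_1$ is square-free. Using \eqref{gauss} modulo $d_q$ and \eqref{kloos} modulo $f_qq_1$, we obtain
\begin{equation}\label{Sq}
S_q(v)\ll q^{(n+1)/2+\ve}(d_q\kappa_q)^{1/2}.
\end{equation}
There are $O((kDV)^\ve)$ possible values of $d_q\le V$, and $O(V^{1/2})$ square-full numbers up to $V$. Summing over $q_1$ first, we see that for $Y\ge1$,
\begin{equation}\label{qsum}
\sum_{\substack{q\le V\\ \max(d_q,f_q)\ge Y}}\Big(\frac{d_q}q\Big)^{1/2}\ll V^{1/2}\sum_{\substack{d,f\le V\\ \max(d,f)\ge Y}}\frac1{d^{1/2}f}\ll(kDV)^\ve\Big(\frac VY\Big)^{1/2},
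\end{equation}
where $d$ and $f$ run over the possible values of $d_q$ and $f_q$.

\subsection{Derivation of Proposition \ref{p1}}

Replace $\psi$ by $1$ in the terms of \eqref{circle} with $v=0$. The result is exactly $M(F)$, since
$$
\int_\R\frac{e(-kw)}{(-iw)^{n/2}}dz=\frac{(2\pi)^{n/2}k^{n/2-1}}{\Gamma(n/2)},\qquad\sum_{q\ge1}q^{-n}S_q(0)=\SSS(F).
$$
By \eqref{psi} and \eqref{Sq}, the error made is
\begin{equation}\label{zero}
\ll\sum_\rho e^{-1/\rho^2}\Big(\frac{k^{1/2}}\rho\Big)^{n/2-1}\sum_{q\le\rho k^{1/2}}q^\ve\Big(\frac{d_q\kappa_q}{qD}\Big)^{1/2}.
\end{equation}
For $n\ge4$ this is $O((kD)^\ve k^{(n-1)/4})$, by \eqref{qsum} with $Y=1$.

Non-zero vectors of $L^*$ have length at least $D^{-1/2}$, whence $\sum_{v\ne0}e^{-\pi|v|^2/\rho^2}\ll(\rho D^{1/2})^n$. The first assertion of Proposition \ref{p1} now follows from \eqref{dyadic}, \eqref{Sq} and \eqref{qsum}.

Suppose that $\xi=0$. By \eqref{ball},
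$$
\sum_{\substack{0\ne v\in L^*\\2v\in\Lambda_q}}e^{-\pi|v|^2/\rho^2}\ll e^{-|v_0|^2/\rho^2}\rho(1+\rho)^{n-1}(D/\kappa_q)^{1/2}.
$$
Hence the terms with $v\ne0$, and with $q$ in any given set $\mc Q$, contribute
\begin{equation}\label{nonzero}
\ll k^{(n-2)/4+\ve}\rho^{2-n/2}e^{-\rho^2/5-|v_0|^2/\rho^2}\sum_{\substack{q\in\mc Q\\q\le\rho k^{1/2}}}(d_q/q)^{1/2}
\end{equation}
to \eqref{dyadic}. For $n\ge5$, summing over all $q$ and $\rho$ gives $O((kD)^\ve k^{(n-1)/4}|v_0|^{(5-n)/2})$. This is the second assertion.

\subsection{Expansions at the cusps}

We record one more consequence of \eqref{poisson}. The series $\theta(\tau)=\sum_{x\in L}e(Q(x)\tau)$ is a modular form of weight $n/2$ for $\Gamma=\Gamma_0(8N)$. Its multiplier is a real character times the $n$th power of the theta multiplier \cite[Proposition 2.1]{Sh}.

Let $\gamma=\left(\begin{smallmatrix}a&b\\q&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$, with $q\ge1$, represent a cusp, and put $c=\gcd(q,8N)$. On applying \eqref{poisson} with $Q$ in place of $F$, we get
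\begin{equation}\label{cusp}
(q\tau+d)^{-n/2}\theta(\gamma\tau)=\sum_{\substack{v\in L^*\\2v\in\Lambda_c}}g_\gamma(v)e(Q(v)\tau),\qquad|g_\gamma(v)|\le(\kappa_c/D)^{1/2},
\end{equation}
where
\begin{equation}\label{g}
g_\gamma(v)=\frac{e(-n/8+dQ(v)/q)}{D^{1/2}q^{n/2}}\sum_{x\in L/qL}e_q(aQ(x)+\langle x,v\rangle).
\end{equation}
For each $c\mid8N$ there are $\varphi(\gcd(c,8N/c))$ cusps, each of width $8N/\gcd(c^2,8N)$. Their total width is at most $8N/c$.

\section{Local solubility and the singular series}\label{s4}

\subsection{Derivation of Proposition \ref{p3}}

Suppose that $p\mid k$, and that $L'\subset L$ is a sublattice of index $1$, $p$ or $p^2$ such that $Q(L')\subset p\Z$ and $L'\otimes\Z_p$ represents $k$. We then replace $(k,Q)$ by $(k/p,\,p^{-1}Q|_{L'})$. This preserves weak \textsf{LSC}, and a solution of the new equation gives one of the old. The new determinant is at most $p^{4-n}D\le D/p$, so $k/D$ does not decrease. After finitely many steps no further replacement is possible. We show that the resulting pair has the required properties. Only the primes $p\mid k$ need attention.

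If $Q$ has a non-singular zero modulo $p$, then Hensel's lemma gives admissibility at $p$. Otherwise all zeros modulo $p$ lie in the radical of the bilinear form, and so they form a subspace of $L/pL$. It has codimension at most $2$, by Chevalley's theorem. Its preimage $L'$ would permit a further replacement, which is impossible.

Now let $n=5$ and suppose that $\nu_p(N_2)>\nu_p(2)$. Choose a basis $x_i$ of $L$ such that the $x_i/N_i$ form a basis of $L^*$. In this basis $Q$ is congruent modulo $p$ to a form in the last three coordinates. That ternary form has a non-trivial zero, by Chevalley's theorem. We may therefore choose an isotropic line in $\F_p^3$ containing the image of a given $p$-adic solution of $Q(x)=k$. The preimage of this line has index $p^2$ in $L$ and again permits a replacement. This contradiction proves \eqref{gcd}.

\subsection{Derivation of Proposition \ref{p4}}

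For odd $p$, the number of non-singular solutions of $Q(x)\equiv k\pmod p$ is either $0$ or at least $p^{n-1}/2$, by the usual evaluation \cite[Lemma 1]{BD}. Admissibility and Hensel's lemma therefore give $\sigma_p(Q-k)\ge c_0$ for all $p$, including $p=2$, where $c_0>0$ depends only on $n$. Since $\sigma_p(Q-k)=1+O(p^{-2})$ for $p\nmid2kD$, the first assertion follows.

For $p\nmid2D_0$ the shift $t\xi_0$ is $p$-integral, and the same evaluation gives $\sigma_p(F_t)\ge1/2$. If also $p\nmid2D_0k_t$, then
$$
\sigma_p(F_t)=\begin{cases}1+O(p^{-2}),&n\ge5,\\[2pt]1+\big(\frac{-2D_0k_t}p\big)p^{-1},&n=4.\end{cases}
$$
Using Siegel's lower bound for $L(1,\chi)$ when $n=4$, we deduce that
\begin{equation}\label{goodp}
\prod_{p\nmid2D_0}\sigma_p(F_t)\gg(kD)^{-\ve}\qquad(|t|\le H).
\end{equation}

Let $p\mid2D_0$ and put $\nu=\nu_p(D_0)$. We have $\sigma_p(F_t)=\sum_{j\ge0}A_j(t)$, where
$$
A_j(t)=p^{-j(n-1)}\sideset{}{^*}\sum_{a\bmod p^j}\ \sum_{x\in L_0/p^jL_0}e_{p^j}(aF_t(x)).
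$$
The function $A_j$ has period $p^j$, and its mean value is the $j$th term of the series for $\sigma_p(Q-k)$. By \eqref{gauss} we have $|A_j(t)|\le p^{(\nu-j(n-3))/2}$.

Put $j_p=\lfloor\nu/(n-3)\rfloor+i_p$, where $i_p\ge0$ is the least integer with $4p^{-(1+i_p)/2}\le c_0/4$. Then $\sum_{j>j_p}|A_j(t)|\le c_0/4$, and so
$$
\sigma_p(F_t)\ge\max\Big\{0,\ \sum_{j\le j_p}A_j(t)-\frac{c_0}4\Big\}.
$$
The right side has period $p^{j_p}$ and mean value at least $c_0/2$. Since $i_p=0$ for large $p$, the product of these periods is $O(D_0^{1/(n-3)})$. It is at most $H$ if $C_n$ is large. The Chinese remainder theorem now gives
$$
\sum_{|t|\le H}\ \prod_{p\mid2D_0}\sigma_p(F_t)\gg H\prod_{p\mid2D_0}\frac{c_0}2\gg HD_0^{-\ve}.
$$
Together with \eqref{goodp}, this proves the proposition.

\section{A power saving in five variables}\label{s5}

In this section we prove Proposition \ref{p2}. Put
$$
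X=D^{1/2},\qquad Y=D^\beta,\qquad J=D/N=N_2N_3N_4N_5,
$$
where $\beta>0$ will be small in terms of $\eta$. Proposition \ref{p1} suffices if $D$ is bounded or $k>DY$. We therefore assume that $D$ is large and $D/Y\le k\le DY$, and we shall show that
\begin{equation}\label{goal}
r(Q-k)=M(Q-k)+O(k^{1+\ve}Y^{-1/2}).
\end{equation}
The proposition then holds with $\delta=\beta/10$. An error of the size allowed in \eqref{goal} will be called \emph{acceptable}. We write $A\lesssim B$ to mean $A\ll_\beta Y^CB$ for an absolute constant $C$. This notation absorbs factors $D^\ve$.

\subsection{The critical range}

Let $\mc R$ be the contribution to \eqref{circle} from
\begin{equation}\label{critical}
\gcd(q,8N)\le Y,\qquad Y^{-8}\le u\le Y.
\end{equation}
We claim that $r(Q-k)-M(Q-k)-\mc R$ is acceptable. Observe that $d_q>Y$ if $\gcd(q,8N)>Y$, and that $\kappa_q\le Y^5$ otherwise. Hence \eqref{zero} is acceptable, by \eqref{qsum}. Moreover, by \eqref{dyadic}, the terms of $\mc R$ with $v=0$ have total modulus $\lesssim X$.

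It remains to consider $v\ne0$. The ranges $\gcd(q,8N)>Y$ and $u>Y$ are acceptable by \eqref{nonzero} and \eqref{qsum}. In the range that is left we have $\kappa_q\le Y^5$ and $k^{-1/2}\le\rho\le2Y^{-4}$. Now
$$
\#\{v\in L^*:0<|v|\le s\}\ll s\lambda_5\prod_{i\le4}(1+s\lambda_i)\ll Xs(s+\lambda_4^{-1})(1+s)^3 .
$$
Thus \eqref{dyadic} is $O(k^{1+\ve}Y^{5/2}(\rho+\lambda_4^{-1}))$. This is acceptable because $\lambda_4\gg D_0^{1/8}\ge Y^4$, and the claim follows.

We estimate $\mc R$ in two ways, according to whether or not $L^*/L$ is nearly cyclic.

\subsection{The case $J>D^{1/20}$}

We have
$$
\mc R=k\int_{1/k}^{2/k}\int_0^1\theta(\tau)W(\tau)e(-k\tau)\,d\alpha\,dy,
$$
where $W$ is the sum of those terms of \eqref{unity} that satisfy \eqref{critical}. The term $\psi(1/y)$ corresponds to $q=0$, and does not satisfy \eqref{critical} since $N\ge D^{1/5}>Y$. It follows that $W$ is $\Gamma$-invariant. Thus $\Phi=y^{5/4}\theta W$ transforms under $\Gamma$ with an automorphy factor of modulus $1$.

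Let $h(\tau)=ky^{3/4}e^{2\pi ky}e(k\alpha)$ for $1/k\le y\le2/k$, and $h(\tau)=0$ otherwise. Let $P_h$ be the Poincar\'e series formed from $h$ with the automorphy factor of $\Phi$. Unfolding shows that $\mc R$ is the inner product of $\Phi$ and $P_h$ on $\Gamma\backslash\mathbb H$, with respect to the measure $y^{-2}d\alpha\,dy$. Hence $|\mc R|\le\|\Phi\|\,\|P_h\|$.

We unfold $\|P_h\|^2$, noting that $h\ll k^{1/4}$. The identity contributes $O(k^{3/2})$. The matrices with lower left entry $c>0$ produce a Kloosterman sum with both frequencies equal to $k$, twisted by the multiplier of $\theta$. This sum is $O(c^{1/2+\ve}\gcd(k,c)^{1/2})$, by the bounds of Weil and Sali\'e. It is multiplied by an integral of a function of size $O(k^{1/2})$, over a region in which $y\asymp1/k$ and $|\tau|\asymp1/c$. This region has measure $O(k/c)$, and is empty unless $c\ll k$. Using \eqref{gcd}, we find that
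\begin{align*}
\|P_h\|^2&\ll k^{3/2+\ve}\Big(1+\sum_{\substack{c\ll k\\N\mid c}}\frac{\gcd(k,c)^{1/2}}{c^{1/2}}\Big)\\
&\ll k^{3/2+\ve}\Big(1+\frac{(k\gcd(k,N))^{1/2}}N\Big)\lesssim D^{3/2}(J/N_2)^{1/2}.
\end{align*}

A planar lattice of covolume $1$ has $O(Y)$ primitive vectors of length at most $Y^{1/2}$. Hence $|W|^2$ is at most $O(Y)$ times the number of terms in $W$. We unfold at each cusp with $c\le Y$, and apply Parseval's identity to \eqref{cusp} for $Y^{-1}\le y\le Y^8$. Writing $R(m)=\#\{v\in L^*:Q(v)=m\}$, we obtain
$$
\|\Phi\|^2\lesssim\frac ND\sum_{m\ge0}R(m)^2e^{-m/Y}\lesssim\frac{X(N_2J)^{2/5}}J,
$$
by Lemma \ref{l1}. Therefore $\mc R\lesssim D(N_2J)^{-1/20}\le D^{1-1/400}$, which is acceptable for small $\beta$.

\subsection{A moment of Sali\'e sums}

For an odd prime $p$, define the real-valued function
$$
K_p(x)=\sum_{\nu\in\F_p,\ \nu^2=x}e_p(\nu).
$$
The remaining case depends on the following estimate. The restriction on the discriminant is essential, since $K_p(P(t))$ is a sum of linear exponentials when $P$ is a square.

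\begin{lemma}\label{l2}
Let $\ell=1800$. Let $T$ be a positive integer, let $q\le T^{200}$ be odd and square-free, and put $K(x)=\prod_{p\mid q}K_p(\alpha_px)$, where $\alpha_p\in\F_p^\times$. Then
$$
\sum_P\Big|\sum_{t=1}^TK(P(t))\Big|^{2\ell}\ll q^{3/2+\ve}T^{2\ell+3},
$$
where $P=At^2+Bt+C$ runs over the polynomials modulo $q$ with $\gcd(B^2-4AC,q)\le T$.
\end{lemma}

\begin{proof}
Put $m=600$, so that $\ell=3m$. Let $\mc P$ be the set of polynomials $At^2+Bt+C$ over $\F_p$ with $B^2\ne4AC$. They are non-constant and square-free. For $\mathbf t\in\F_p^{2\ell}$ put
$$
C_p(\mathbf t)=\sum_{P\in\mc P}\prod_{i=1}^{2\ell}K_p(P(t_i))\ll p^3.
$$
We shall find a set $Z_p\subset\F_p^{2\ell}$ such that
\begin{equation}\label{strat}
C_p(\mathbf t)\ll p^{3/2}\quad(\mathbf t\notin Z_p),\qquad\#(Z_p\cap I^{2\ell})\ll(\#I)^{2\ell-m}\quad(I\subset\F_p).
\end{equation}
For bounded $p$ we may take $Z_p=\emptyset$, so suppose that $p$ is large.

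Following Xu, we begin with the identity
$$
\sum_{\mathbf t}C_p(\mathbf t)^{2m}=\sum_{P_1,\ldots,P_{2m}\in\mc P}\Big(\sum_{t\in\F_p}\prod_{j=1}^{2m}K_p(P_j(t))\Big)^{2\ell}.
$$
The inner sum is the sum of $e_p(\nu_1+\cdots+\nu_{2m})$ over the curve $\nu_j^2=P_j(t)$ $(j\le2m)$. This curve has bounded degree, and each of its components dominates the $t$-line. By Bombieri's form of Weil's bound \cite[Theorem 6]{Bo}, the sum is $O(p^{1/2})$ unless $\sum\nu_j$ is constant on some geometrically irreducible component.

Suppose that this happens, and group the $P_j$ into classes of proportional polynomials. The square roots of distinct monic square-free polynomials, including $1$, are linearly independent over $\overline{\F}_p$. Hence the leading coefficients $c_j$ in each class satisfy $\sum\pm\sqrt{c_j}=0$. A class of size $s$ thus has $s\ge2$, and can be chosen in $O(p^2\cdot p^{s-1})=O(p^{3s/2})$ ways. There are therefore $O(p^{3m})$ exceptional tuples, and
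\begin{equation}\label{moment}
\sum_{\mathbf t}C_p(\mathbf t)^{2m}\ll p^{3m+2\ell}+p^{6m+\ell}\ll p^{3m+2\ell}.
\end{equation}

We now use the main theorem of Chatzidakis, van den Dries and Macintyre \cite{CDM}. Given a formula $\varphi(x,y)$ in the language of rings, it provides finitely many pairs $(d,\mu)$, with $d\in\Z_{\ge0}$ and $\mu>0$, having the following two properties. Each non-empty set $\{x:\varphi(x,y)\}$ over $\F_p$ has $\mu p^d+O_\varphi(p^{d-1/2})$ points for one of these pairs. The parameters $y$ belonging to a given pair are defined by a formula independent of $p$. We assign the pair $(0,0)$ to the empty set.

Let $V_j(\mathbf t)$ be the set of $(P,\nu_1,\ldots,\nu_{2\ell})$ with $P\in\mc P$, $\nu_i^2=P(t_i)$ and $\sum\nu_i=j$. The scaling $(P,\nu)\mapsto(\lambda^2P,\lambda\nu)$ shows that $\#V_j(\mathbf t)$ is the same for all $j\ne0$. Hence
$$
C_p(\mathbf t)=\#V_0(\mathbf t)-\#V_1(\mathbf t),\qquad\#V_1(\mathbf t)\ll p^2.
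$$
Let $Z_p$ consist of those $\mathbf t$ for which $V_0(\mathbf t)$ and $V_1(\mathbf t)$ have different pairs, at least one of them with $d\ge2$. This set is defined by a fixed formula. Outside $Z_p$ we have $C_p(\mathbf t)\ll p^{3/2}$. On $Z_p$ we have $|C_p(\mathbf t)|\gg p^2$, so \eqref{moment} gives $\#Z_p\ll p^{2\ell-m}$.

To finish the proof of \eqref{strat}, we note that any set $Z\subset\F_p^s$ defined by a fixed formula, with $\#Z\ll p^d$, has $O((\#I)^d)$ points in $I^s$. This follows by induction on $s$. Indeed, the non-empty fibres of the projection to $\F_p^{s-1}$ have either $O(1)$ or $\gg p$ points. The corresponding base points form two definable sets, of sizes $O(p^d)$ and $O(p^{d-1})$ respectively, to which the inductive hypothesis applies.

We return to the modulus $q$. For $\mathbf t\in[1,T]^{2\ell}$, let $b(\mathbf t)$ be the product of the primes $p\mid q$ for which $\mathbf t\bmod p\in Z_p$. Fix $g=\gcd(B^2-4AC,q)\le T$, expand the $2\ell$th power, and apply the Chinese remainder theorem, absorbing $\alpha_p$ into $P$. We use the trivial bound at the primes dividing $gb(\mathbf t)$ and \eqref{strat} at the others. After summing over $g$, the sum in the lemma is
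$$
\ll q^{3/2+\ve}T^{3/2}\sum_{\mathbf t}b(\mathbf t)^{3/2}.
$$
The $\mathbf t$ with $b(\mathbf t)\le T$ contribute at most $T^{2\ell+3/2}$ to the last sum. If $b(\mathbf t)>T$, then $b(\mathbf t)$ has either a prime factor exceeding $T$ or a divisor $b'\in(T^{1/2},T]$. By \eqref{strat}, a given such prime occurs for $O(T^{2\ell-m})$ vectors $\mathbf t$, and a given $b'$ for $O(q^\ve T^{2\ell}b'^{-m})$ vectors. These $\mathbf t$ therefore contribute $O(q^{3/2+\ve}T^{2\ell-m/2})=O(q^\ve T^{2\ell})$. The lemma follows.
\end{proof}

\subsection{The case $J\le D^{1/20}$}

By \eqref{nonzero} and \eqref{qsum}, the moduli with $\max(d_q,f_q)\ge Y$ or $q<k^{1/2}Y^{-5}$ make an acceptable contribution to $\mc R$. Let $\mc Q$ be the set of remaining moduli. Each has the form $q=q_0q_1$, with $q_0=d_qf_q\le Y^2$ and $X\lesssim q\lesssim X$. By \eqref{dyadic} their contribution is $\lesssim\sum_{q\in\mc Q}U_q^*$, where $U_q^*$ is the supremum of $|U_q(w)|$ for $Y^{-8}\le u\le Y$. We shall prove that
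\begin{equation}\label{burgess}
\sum_{q\in\mc Q}U_q^*\lesssim X^2\big(X^{-1/(40\ell)}+D_0^{-1/2}\big).
\end{equation}
Since $D_0\ge D^\eta$, this is acceptable when $\beta$ is small enough.

For $p\mid q_1$, Sali\'e's evaluation \cite[Lemma 12.4]{IK} shows that the sum over $a$ in \eqref{kloos} is $p^{1/2}K_p(4kQ(v))$, up to a factor of modulus $1$ that is independent of $v$. By multiplicativity,
$$
U_q(w)=\sum_{v\in L^*}B(v)K(Q(v))e(\zeta Q(v)),\qquad\zeta=-\frac1{q^2w}.
$$
Here $K\lesssim1$ is a function modulo $q_1$ of the kind in Lemma \ref{l2}, and $B(v)\lesssim1$ depends only on $v$ modulo $q_0L^*$. Moreover $\operatorname{Im}\zeta=1/u\ge1/Y$ and $|\zeta|=q^{-1}(uy)^{-1/2}\lesssim1$.

Put $T=\lfloor X^{1/100}\rfloor$ and
$$
\mc B=\{v\in L^*:|v|\le Y\},\qquad\mc H=\{h\in L^*:0<|h|\le T^{-2}\}.
$$
Then $\#\mc B\lesssim X$ by \eqref{ball}. Since $L^*$ has covolume $1/X$, the box principle gives $\#\mc H\gg XT^{-10}$.

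We replace $v$ by $v+q_0th$, and average over $h\in\mc H$ and $1\le t\le T$. The shift leaves $B$ unchanged. It has length at most $Y^2/T$, so by the mean value theorem it may be removed from $e(\zeta Q(v+q_0th))$ at a total cost $\lesssim X/T$. The vectors outside $\mc B$ are negligible. Hence
\begin{equation}\label{shift}
U_q^*\lesssim\frac XT+\frac1{T\#\mc H}\sum_{v\in\mc B}\sum_{h\in\mc H}\Big|\sum_{t=1}^TK(P_{v,h}(t))\Big|,
\end{equation}
where
$$
P_{v,h}(t)=Q(v)+q_0\langle v,h\rangle t+q_0^2Q(h)t^2.
$$

Up to a unit modulo $q_1$, the discriminant of $P_{v,h}$ is the integer
$$
\partial(v,h)=D^2\big(\langle v,h\rangle^2-|v|^2|h|^2\big)\lesssim D^2,
$$
which does not depend on $q$. It vanishes only if $v$ is parallel to $h$. For given $h$ this happens for $\lesssim1/|v_0|=XD_0^{-1/2}$ vectors $v\in\mc B$. If $\partial(v,h)\ne0$, the divisor bound shows that $\gcd(\partial(v,h),q_1)>T$ for $\lesssim X/T$ moduli $q$. Thus the triples $(q,v,h)$ with $\gcd(\partial(v,h),q_1)>T$ contribute $\lesssim X^2(D_0^{-1/2}+T^{-1})$ to \eqref{burgess}.

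For the other triples we use Lemma \ref{l2}. Let $E_q$ be the number of pairs $v,v'\in\mc B$ with $Q(v)\equiv Q(v')\pmod{q_1}$. By Lemma \ref{l1} there are $\lesssim XJ$ pairs with $Q(v)=Q(v')$. Any other pair is counted for $\lesssim1$ moduli, because $q_0\le Y^2$ and $q_1$ divides the non-zero integer $2D(Q(v)-Q(v'))$. Hence
\begin{equation}\label{energy}
\sum_{q\in\mc Q}E_q\lesssim X^2J.
\end{equation}
Let $n_q(P)$ be the number of $(v,h)\in\mc B\times\mc H$ with $P_{v,h}\equiv P\pmod{q_1}$. Then $\sum_Pn_q(P)\lesssim X\#\mc H$. On comparing constant and leading coefficients, we see that $\sum_Pn_q(P)^2\le E_q^2$. By H\"older's inequality and Lemma \ref{l2}, the remaining part of \eqref{shift} is
$$
\lesssim\frac{(X\#\mc H)^{1-1/\ell}E_q^{1/\ell}(X^{3/2}T^{2\ell+3})^{1/(2\ell)}}{T\#\mc H}
\ll X\Big(\frac{E_q}X\Big)^{1/\ell}\Big(\frac{T^{23}}{X^{1/2}}\Big)^{1/(2\ell)}.
$$
By \eqref{energy} and a second application of H\"older's inequality, the sum of this over $\mc Q$ is
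$$
\lesssim X^2(J^2T^{23}X^{-1/2})^{1/(2\ell)}.
$$
Since $J\le X^{1/10}$, we have $J^2T^{23}X^{-1/2}\le X^{-7/100}$. This proves \eqref{burgess}, and with it Proposition \ref{p2}.

\section{Four variables}\label{s6}

We shall prove that $Q$ represents $k$ whenever $n=4$, the pair $(k,Q)$ is admissible, and $k\gg D^{3/2+\ve}$. As in the work of Rouse \cite{R2} and Waibel \cite{Wa}, we bound a Petersson norm by means of the expansions at the cusps. Waibel \cite[Theorem 3]{Wa} shows that the squared norm of the cuspidal part of $\theta$ can have order $D$, which would only give the exponent $2$. For such forms we shall compare $\theta$ with an average over part of the genus.

\subsection{Coefficients of cusp forms}

For a cusp form $g$ of weight $2$ and level $M$, let $a_g(j)$ denote its coefficients and put $\|g\|^2=\int_{\Gamma_0(M)\backslash\mathbb H}|g|^2\,d\alpha\,dy$. We need a consequence of Deligne's bound that is uniform in $\gcd(k,M)$. Related estimates are given by Schulze-Pillot and Yenirce \cite{SPY}.

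\begin{lemma}\label{l3}
For $g\in S_2(\Gamma_0(M),\chi)$ we have $a_g(k)\ll(kM)^\ve k^{1/2}\|g\|$.
\end{lemma}

\begin{proof}
There is an orthogonal decomposition $g=\sum_fg_f$, where $f$ runs over normalised newforms of level $M_f\mid M$, and
$$
g_f(\tau)=\sum_{d\mid M/M_f}c_d\,d\,f(d\tau).
$$
We have $a_{g_f}(jj')=a_{g_f}(j)a_f(j')$ when $j\mid M^\infty$ and $\gcd(j',M)=1$. Comparing the residues of the Rankin--Selberg series at $s=2$, we find that
$$
\frac{\|g_f\|^2}{\|f\|^2}=\frac{\sum_{j\mid M^\infty}|a_{g_f}(j)/j|^2}{\sum_{j\mid M^\infty}|a_f(j)/j|^2},
$$
with both norms taken at level $M$. The sequence $a_{g_f}(j)/j$ is the Dirichlet convolution of $c_j$ and $a_f(j)/j$. On $j\mid M^\infty$, the latter sequence and its Dirichlet inverse have $\ell^1$-norm $O(M^\ve)$, by Deligne's bound. It follows that $\sum|c_d|^2\ll M^\ve\|g_f\|^2/\|f\|^2$. Using Deligne's bound again, we obtain
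$$
a_{g_f}(k)\ll(kM)^\ve k^{1/2}\Big(\frac M{M_f}\Big)^{1/2}\frac{\|g_f\|}{\|f\|}\le(kM)^\ve k^{1/2}\frac{\|g_f\|}{\|f\|_0},
$$
where $\|f\|_0$ is the norm at level $M_f$.

By Cauchy's inequality it remains to show that $S=\sum\|f\|_0^{-2}\ll1$, where the sum is over the newforms of one level. The cusp form $\sum f/\|f\|_0^2$ has first coefficient $S$ and squared norm $S$. Integrating over the strip $y>1$ gives $S^2\ll S$, as required.
\end{proof}

\subsection{Derivation of Theorem \ref{t3}}

Let $\Phi$ be a modular form of weight $2$ for $\Gamma$, with the same character as $\theta$. Let $\sum_ma_\gamma(m)e(m\tau)$ be its expansion at a cusp $\gamma$ of width $w_\gamma$. Then its cuspidal projection $g$ satisfies
\begin{equation}\label{norm}
\|g\|^2\ll\sum_\gamma w_\gamma\Big(|a_\gamma(0)|^2+\sum_{m>0}\frac{|a_\gamma(m)|^2}me^{-4m}\Big).
\end{equation}
To see this, write a fundamental domain as a union of translates of the standard one, grouped by cusp. In the part $y>1$ at each cusp, the constant term of $\Phi$ may be removed without changing $\langle\Phi,g\rangle=\|g\|^2$. Cauchy's inequality and Parseval's identity on $y\ge\sqrt3/2$ then give \eqref{norm}.

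We insert \eqref{cusp} into \eqref{norm}. By \eqref{sphere}, the number of vectors in \eqref{cusp} of a given length $\rho$ is
$$
\ll D^\ve(1+\rho)^4\prod_{i\ge2}\frac{N_i}{\gcd(c,N_i)}\le D^\ve(1+\rho)^4\frac{cD}{\kappa_cN}.
$$
The factor $cD/(\kappa_cN)$ is cancelled by $|g_\gamma(v)|^2\le\kappa_c/D$ and the total width $O(N/c)$. Hence the cuspidal part $g$ of $\theta$ satisfies
\begin{equation}\label{norm2}
\|g\|^2\ll D^\ve\Big(1+\sum_{0\ne v\in L^*}|v|^{-2}e^{-|v|^2}\Big).
\end{equation}
The multiples of $v_0$ contribute $O(D/D_0)$ to the sum. All other vectors have length $\gg1/\lambda_3$. For $\rho\gg1/\lambda_3$ there are $O(\rho^2(1+\rho)^2D^{1/2})$ vectors of length at most $\rho$, and so
\begin{equation}\label{off}
\sum_{v\in L^*\setminus\Z v_0}|v|^{-2}e^{-|v|^2}\ll D^{1/2+\ve}.
\end{equation}

Suppose first that $D_0\ge D^{1/2}$. Then $\|g\|^2\ll D^{1/2+\ve}$. By Siegel's theorem \cite{Si}, the $k$th coefficient of $\theta-g$ is $M(Q-k)$. Lemma \ref{l3} therefore gives
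$$
r(Q-k)=M(Q-k)+O\big((kD)^\ve k^{1/2}D^{1/4}\big).
$$
Since $M(Q-k)\gg(kD)^{-\ve}kD^{-1/2}$ by Proposition \ref{p4}, this is positive for $k\gg D^{3/2+\ve}$.

Now suppose that $D_0<D^{1/2}$. Let $G$ be the special orthogonal group of $v_0^\perp$, acting trivially on $v_0$. Consider the lattices $L'=\sigma L$, where $\sigma$ runs over the finite adelic points of $G$. They lie in the genus of $L$, the vector $v_0$ is primitive in $L'^*$, and $L'\cap v_0^\perp$ has determinant $D_0$. Any $v\in L'^*\setminus\Z v_0$ projects to a non-zero vector of the dual of $L'\cap v_0^\perp$. Hence
$$
|v|^2\ge1/D_0>D_0/D=|v_0|^2 .
$$
Thus $v_0$ is a shortest vector of $L'^*$, and \eqref{off} holds for $L'$ too.

The map $\sigma$ induces an isomorphism $L/qL\to L'/qL'$ that preserves $Q(x)$ and $\langle x,v_0\rangle$ modulo $q$. By \eqref{g}, the terms with $v\in\Z v_0$ cancel in the expansion of $\theta_L-\theta_{L'}$ at every cusp. This difference is therefore a cusp form, and the proof of \eqref{norm2}, with \eqref{off}, gives
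$$
\|\theta_L-\theta_{L'}\|^2\ll D^{1/2+\ve}.
$$
By Lemma \ref{l3}, the numbers of representations of $k$ by $L$ and by $L'$ differ by $O((kD)^\ve k^{1/2}D^{1/4})$.

Finally we average over $\sigma$ modulo $G(\mathbb Q)$, with respect to the invariant probability measure. The slice $\langle x,v_0\rangle=t$ of $L'$ projects onto the ternary coset $\sigma(L_0+t\xi_0)$. Siegel's theorem for cosets \cite{Si,vdB} states that the average number of representations of $k_t>0$ by these cosets is $M(F_t)$. If $k\gg D^{3/2}$, then $H\ge C_4D_0$. By Proposition \ref{p4}, the average number of representations of $k$ by $L'$ is then at least
$$
\sum_{|t|\le H}M(F_t)\gg(kD)^{-\ve}\frac{Hk^{1/2}}{D_0^{1/2}}=(kD)^{-\ve}\frac k{D^{1/2}}.
$$
Once again $r(Q-k)>0$ for $k\gg D^{3/2+\ve}$. This completes the proof of Theorem \ref{t3}.

\end{document}
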